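\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\las}{\operatorname{las}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Certifying the stability number with sums of squares:\\
the de Klerk--Pasechnik conjecture and its sharpness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 2002 de Klerk and Pasechnik conjectured that their semidefinite bound $\vartheta^{(r)}(G)$ equals the stability number $\alpha(G)$ at level $r=\alpha(G)-1$. We prove this conjecture. The proof is an explicit certificate of flag algebra type, given by one formula for all values of $\alpha(G)$. We also show that the level is optimal: for every $k\ge2$ there are arbitrarily large graphs $G$ of order $n$ with
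\[
\alpha(G)=k\qquad\text{and}\qquad \vartheta^{(k-2)}(G)\ge c_k\,n^{1/k^2},
\]
where $c_k>0$ depends only on $k$. All proofs can be checked by hand.
\end{abstract}

\section{Introduction}

Tur\'an's theorem~\cite{Tur} says that the balanced complete $k$-partite graph has the most edges among graphs of a given order with no clique on $k+1$ vertices. Motzkin and Straus~\cite{MS} recast it as an inequality for a quadratic form, which we state for the complementary graph. Let $G=(V,E)$ have adjacency matrix $A$, and let $\alpha(G)$ be the largest size of a stable (that is, independent) set in $G$. Take a variable $x_i$ for each $i\in V$, and for a real $\gamma$ put
\[
\sigma=\sum_{i\in V}x_i\qquad\text{and}\qquad f_\gamma=\gamma\, x^T(I+A)x-\sigma^2 .
\]
The Motzkin--Straus theorem states that $f_\gamma$ is non-negative on the non-negative orthant if and only if $\gamma\ge\alpha(G)$.

One may ask whether this non-negativity can be certified by sums of squares, since such certificates can be found by semidefinite programming. Using cones introduced by Parrilo~\cite{Par}, de Klerk and Pasechnik~\cite{dKP} defined, for every integer $r\ge0$,
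\[
\vartheta^{(r)}(G)=\inf\left\{\gamma:\ \sigma^rf_\gamma\text{ is a sum of squares after substituting }x_i=y_i^2\right\}.
\]
Pe\~na, Vera and Zuluaga~\cite{PVZ} considered simpler certificates. Call a form \emph{elementary} if it is a non-negative linear combination of monomials and of products $m\,\ell^2$, where $m$ is a monomial and $\ell$ is a linear form. Their bound is
\[
\nu^{(r)}(G)=\inf\left\{\gamma:\ \sigma^rf_\gamma\text{ is elementary}\right\}.
\]
Both sequences are non-increasing in $r$. The number $\vartheta^{(0)}(G)$ is Schrijver's strengthening of the Lov\'asz theta function, and already the 5-cycle has $\vartheta^{(0)}(C_5)=\sqrt5>2$.

De Klerk and Pasechnik conjectured that
\[
\vartheta^{(\alpha(G)-1)}(G)=\alpha(G)
\]
for every graph $G$, and proved this when $\alpha(G)\le2$. Pe\~na, Vera and Zuluaga~\cite{PVZ} verified the conjecture for $\alpha(G)\le6$, and Gvozdenovi\'c and Laurent~\cite{GL} for $\alpha(G)\le8$. For a long time it was not even known whether some level is always exact. Laurent and Vargas~\cite{LV} proved this for graphs without critical edges. Then Schweighofer and Vargas~\cite{SV} proved it for all graphs, by an argument that gives no bound on the level. Vargas, Vera and Dickinson~\cite{VVD} found graphs that need at least $\alpha(G)-1$ levels in related, more restrictive hierarchies. We are not aware of an earlier proof of the conjecture for any value $\alpha(G)\ge9$.

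Our approach comes from extremal graph theory. A product $m\,\ell^2$ plays the role of a square in Razborov's flag algebras~\cite{Raz}, with $m$ recording the labeled vertices. Bennett, Dudek, Lidick\'y and Pikhurko~\cite{BDLP} minimized the density of 5-cycles at all edge densities $1-1/k$ simultaneously, using a flag algebra certificate whose entries are explicit functions of $k$. Their starting point was that every square in it has to vanish on the $k$-partite Tur\'an graph. We use this idea with up to $k-1$ labeled vertices in place of one, and combine it with a double count that goes back to Moon and Moser~\cite{MM}.

Our main theorem confirms the conjecture, even for the simpler certificates.

\begin{theorem}\label{thm:main}
Let $G$ be a graph with $\alpha(G)=k\ge1$. Then $\sigma^{k-1}f_k$ is elementary, and
\[
\vartheta^{(k-1)}(G)=\nu^{(k-1)}(G)=k.
\]
\end{theorem}

The second result shows that the level $k-1$ cannot be lowered for any $k$. One level earlier, the bound is not controlled by any function of $k$.

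\begin{theorem}\label{thm:sharp}
For every integer $k\ge2$ there are $c_k>0$ and graphs $G$ of arbitrarily large order $n$ such that $\alpha(G)=k$ and
\[
\vartheta^{(k-2)}(G)\ge c_k\,n^{1/k^2}.
\]
\end{theorem}

Thus the number of levels needed for graphs with stability number $k$ is exactly $k-1$ in the worst case. For $k=2$, Theorem~\ref{thm:sharp} reflects the known fact that the theta function can be polynomially large when $\alpha(G)=2$; see Alon~\cite{Alon}, who obtained the optimal exponent $1/3$.

We prove Theorem~\ref{thm:main} in Section~\ref{sec:main} and Theorem~\ref{thm:sharp} in Section~\ref{sec:sharp}. In Section~\ref{sec:las} we find the corresponding threshold for the Lasserre hierarchy.

\section{Proof of the main theorem}\label{sec:main}

Throughout this section, $G$ is a graph with $\alpha(G)=k$.

\subsection{Lower bound}

The substitution $x_i=y_i^2$ turns every monomial into a square. Hence it turns an elementary form into a sum of squares, and $\vartheta^{(r)}(G)\le\nu^{(r)}(G)$. If $\sigma^rf_\gamma$ becomes a sum of squares, then its value at the indicator vector of a maximum stable set is non-negative. This value is $k^r(\gamma k-k^2)$, so $\gamma\ge k$. Therefore
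\begin{equation}\label{eq:chain}
k\le\vartheta^{(r)}(G)\le\nu^{(r)}(G)\qquad\text{for all }r\ge0 .
\end{equation}

\subsection{Upper bound}

\subsubsection{Preliminaries}

For $K\subseteq V$ write $x^K=\prod_{i\in K}x_i$. Let $\mathcal S_s$ be the family of stable sets of size $s$, and let
\[
P_s=\sum_{K\in\mathcal S_s}x^K .
\]
Then $P_1=\sigma$, $2P_2=\sigma^2-x^T(I+A)x$ and $P_{k+1}=0$.

Say that a vertex $j$ \emph{meets} a vertex $i$ if $j=i$ or $ij\in E$. For a stable set $K$ we define two linear forms:
\begin{itemize}
\item $N_K$ is the sum of $x_j$ over the vertices $j$ that meet no vertex of $K$;
\item $R_K$ is the sum of $x_j$ over the vertices $j$ that meet at least two vertices of $K$.
\end{itemize}
So $x_j$ appears in $N_K$ exactly when $K\cup\{j\}$ is a stable set of size $|K|+1$. The next lemma is the Moon--Moser double count, written as an identity of polynomials.

\begin{lemma}\label{lem:count}
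For every $s\ge1$,
\begin{align}
\sum_{K\in\mathcal S_s}x^KN_K&=(s+1)P_{s+1},\label{eq:first}\\
\sum_{K\in\mathcal S_s}x^KN_K^2&=\sigma P_{s+1}+s(s+2)P_{s+2}-\sum_{L\in\mathcal S_{s+1}}x^LR_L.\label{eq:second}
\end{align}
\end{lemma}

\begin{proof}
Each $L\in\mathcal S_{s+1}$ can be written as $K\cup\{i\}$ with $K\in\mathcal S_s$ in $s+1$ ways. This gives~\eqref{eq:first}. Expanding one of the two factors $N_K$ in the same way, we get
\begin{equation}\label{eq:expand}
\sum_{K\in\mathcal S_s}x^KN_K^2=\sum_{L\in\mathcal S_{s+1}}x^L\sum_{i\in L}N_{L\setminus\{i\}}.
\end{equation}
Fix $L$ and consider the coefficient of $x_j$ in the inner sum. It is $s+1$ if $j$ meets no vertex of $L$, it is $1$ if $j$ meets exactly one, and it is $0$ otherwise. Thus the inner sum equals
\[
(s+1)N_L+(\sigma-N_L-R_L)=\sigma+sN_L-R_L .
\]
Substitute this into~\eqref{eq:expand} and apply~\eqref{eq:first} with $s+1$ in place of $s$.
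\end{proof}

\subsubsection{The certificate}

For $1\le s\le k-1$ define
\begin{equation}\label{eq:Q}
Q_s=\sum_{K\in\mathcal S_s}x^K\bigl(kN_K-(k-s)\sigma\bigr)^2+k^2\sum_{L\in\mathcal S_{s+1}}x^LR_L .
\end{equation}
This is an elementary form of degree $s+2$. For $1\le s\le k$ define
\[
D_s=(k-s)\sigma P_s-k(s+1)P_{s+1}.
\]
At the two ends of this range we have
\begin{equation}\label{eq:ends}
D_1=(k-1)\sigma^2-2kP_2=f_k\qquad\text{and}\qquad D_k=-k(k+1)P_{k+1}=0 .
\end{equation}

\begin{lemma}\label{lem:rec}
For $1\le s\le k-1$ we have $Q_s=(k-s)\sigma D_s-ksD_{s+1}$.
\end{lemma}

\begin{proof}
Expand the squares in~\eqref{eq:Q} and apply Lemma~\ref{lem:count}. The terms containing $R_L$ cancel, leaving
\[
Q_s=(k-s)^2\sigma^2P_s-k\bigl(2(k-s)(s+1)-k\bigr)\sigma P_{s+1}+k^2s(s+2)P_{s+2}.
\]
On the other hand,
\begin{align*}
(k-s)\sigma D_s&=(k-s)^2\sigma^2P_s-k(k-s)(s+1)\sigma P_{s+1},\\
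-ksD_{s+1}&=-ks(k-s-1)\sigma P_{s+1}+k^2s(s+2)P_{s+2}.
\end{align*}
These add up to $Q_s$, because $s(k-s-1)=(k-s)(s+1)-k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Define positive numbers $a_1,\dots,a_k$ by $a_1=1$ and $a_{s+1}=a_s\,ks/(k-s)$. By Lemma~\ref{lem:rec},
\[
\frac{a_s}{k-s}\,\sigma^{k-1-s}Q_s=a_s\sigma^{k-s}D_s-a_{s+1}\sigma^{k-s-1}D_{s+1}.
\]
Sum this over $s=1,\dots,k-1$. The right-hand side telescopes, and~\eqref{eq:ends} gives
\begin{equation}\label{eq:main}
\sigma^{k-1}f_k=\sum_{s=1}^{k-1}\frac{k^{s-1}(s-1)!}{(k-1)(k-2)\cdots(k-s)}\;\sigma^{k-1-s}\,Q_s .
\end{equation}
(For $k=1$ both sides are zero.) Multiplying an elementary form by $\sigma$ keeps it elementary, so the right-hand side of~\eqref{eq:main} is elementary. Hence $\nu^{(k-1)}(G)\le k$, and the theorem follows from~\eqref{eq:chain}.
\end{proof}

As an illustration, let $G=C_7$, so $k=3$, and set all variables to $1$. Then $\sigma=7$, $f_3=14$, $Q_1=91$ and $Q_2=245$. Identity~\eqref{eq:main} reads $49\cdot14=\frac12\cdot7\cdot91+\frac32\cdot245$.

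\subsubsection{Choosing the squares}

Let us explain where~\eqref{eq:Q} comes from. The form $f_k$ vanishes at the indicator vector of a maximum stable set $M$. In the complementary graph this vector describes the limit of the $k$-partite Tur\'an graphs. As in~\cite{BDLP}, every term of a certificate must vanish there too. If $K\subseteq M$ has size $s$, then $x^K=1$, $N_K=k-s$ and $\sigma=k$ at this point. So the only combination of $N_K$ and $\sigma$ that can be squared is, up to a scalar, $kN_K-(k-s)\sigma$.

In the Moon--Moser argument one compares $N_K$ with its mean. This leads to an inequality that is quadratic in the counts $P_s$, and iterating it requires division by these counts. Comparing $N_K$ with its value on the Tur\'an graph leads instead to Lemma~\ref{lem:rec}, which is linear in the counts. Its only multiplier is $\sigma$, the one that the conjecture allows.

\section{Sharpness}\label{sec:sharp}

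Here we prove Theorem~\ref{thm:sharp}. Fix $k\ge2$ and a large odd prime $q$. We construct a graph with stability number $k$, together with a linear functional which, on polynomials of degree at most $k$, behaves like the expectation over a large random stable set.

\subsection{The construction}

We use the clique-free pseudorandom graphs of Bishnoi, Ihringer and Pepe~\cite{BIP}, and derive the properties that we need. Fix a non-square $\zeta\in\mathbb F_q$. For $m\ge0$ equip $\mathbb F_q^{m+1}$ with the non-degenerate form
\[
\langle u,v\rangle=u_1v_1+\dots+u_mv_m+\zeta u_{m+1}v_{m+1}.
\]
The vertices of the graph $H_m$ are the one-dimensional subspaces spanned by vectors $u$ with $\langle u,u\rangle=1$. Two vertices are adjacent if they are orthogonal. Let $n_m$ be the order of $H_m$, and note that $n_0=0$. For $m\ge1$ the equation $\langle u,u\rangle=1$ has $q^m\pm q^{\lfloor m/2\rfloor}$ solutions, see~\cite[Theorems~6.26 and~6.27]{LN}. Each vertex contains exactly two of them, so
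\begin{equation}\label{eq:nm}
q^m/3\le n_m\le q^m\qquad\text{for }m\ge1.
\end{equation}

A clique of size $b\le m$ in $H_m$ is represented by $b$ orthonormal vectors. By Witt's extension theorem, some isometry of $\mathbb F_q^{m+1}$ maps them to the first $b$ standard basis vectors. Hence
\begin{equation}\label{eq:link}
\text{the common neighborhood of a $b$-clique of $H_m$ induces a copy of $H_{m-b}$.}
\end{equation}
In particular, $H_m$ is $n_{m-1}$-regular for $m\ge1$, and its clique number is $m$.

Let $G$ be the complement of $H_k$. Then $\alpha(G)=k$, and $G$ has $n=n_k\le q^k$ vertices. Let $B$ be a stable set of $G$ of size $b$, and let $0\le s\le k-b$. Denote by $\Omega_s(B)$ the set of ordered $s$-tuples of distinct vertices outside $B$ that together with $B$ form a stable set, and write $\Omega_s=\Omega_s(\emptyset)$. By~\eqref{eq:link},
\begin{equation}\label{eq:omega}
|\Omega_s(B)|=n_{k-b}\,n_{k-b-1}\cdots n_{k-b-s+1}=|\Omega_{b+s}|/|\Omega_b| .
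\end{equation}
It follows that if $(S,T)$ is uniform in $\Omega_{s+t}(B)$, where $S$ has length $s$, then $S$ is uniform in $\Omega_s(B)$, and given $S$ the tuple $T$ is uniform in $\Omega_t(B\cup S)$. The same holds with $S$ and $T$ exchanged. For a function $g$ on $\Omega_s(B)$ we write $\|g\|=(\E\, g^2)^{1/2}$, with respect to the uniform measure.

The next lemma says that $S$ and $T$ are almost independent. Its inductive step is the known bound for complement (or swap) walks on high-dimensional expanders, due to Dikstein and Dinur~\cite{DD}; see also Alev, Jeronimo and Tulsiani~\cite{AJT}. We include the short proof. Put $\eps=3q^{-1/2}$.

\begin{lemma}\label{lem:mix}
Let $B$ be a stable set with $|B|+s+t\le k$, and let $(S,T)$ be uniform in $\Omega_{s+t}(B)$. Then all real functions $g$ on $\Omega_s(B)$ and $h$ on $\Omega_t(B)$ satisfy
\[
\bigl|\Cov\bigl(g(S),h(T)\bigr)\bigr|\le st\,\eps\,\|g\|\,\|h\| .
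\]
\end{lemma}

\begin{proof}
We use induction on $s+t$, for all $B$ at once. If $st=0$, then the covariance is zero.

Let $s=t=1$. By~\eqref{eq:link}, $(S,T)$ is a uniform ordered edge of $H_m$, where $m=k-|B|\ge2$. We may assume that $g$ and $h$ have mean zero, since subtracting the mean does not increase the norm. Let $\Pi$ be the $0/1$ matrix of the orthogonality relation on all one-dimensional subspaces of $\mathbb F_q^{m+1}$. Counting the points in one hyperplane and in the intersection of two hyperplanes gives
\[
\Pi^2=q^{m-1}I+\frac{q^{m-1}-1}{q-1}\,J,
\]
where $J$ is the all-ones matrix. So $\Pi$ multiplies the length of every vector with zero sum by $q^{(m-1)/2}$. Extend $g$ and $h$ by zeros outside $V(H_m)$. Using~\eqref{eq:nm}, we obtain
\[
\bigl|\Cov\bigl(g(S),h(T)\bigr)\bigr|=\frac{|g^T\Pi h|}{n_mn_{m-1}}\le\frac{q^{(m-1)/2}}{n_{m-1}}\,\|g\|\,\|h\|\le\eps\,\|g\|\,\|h\| .
\]

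In the remaining cases we may assume by symmetry that $t\ge2$. Let $T'$ consist of the first $t-1$ entries of $T$, and let $\bar h(T')=\E[h(T)\mid T']$. Then
\[
\Cov\bigl(g(S),h(T)\bigr)=\E\Bigl[\Cov\bigl(g(S),h(T)\bigm| T'\bigr)\Bigr]+\Cov\bigl(g(S),\bar h(T')\bigr).
\]
Apply the case $(s,1)$ with the stable set $B\cup T'$, followed by the Cauchy--Schwarz inequality. This bounds the first term in absolute value by $s\eps\|g\|\|h\|$. Since $\|\bar h\|\le\|h\|$, the case $(s,t-1)$ bounds the second term by $s(t-1)\eps\|g\|\|h\|$.
\end{proof}

\subsection{A positive functional}

Set
\[
\tau=\left(\frac{\sqrt q}{500\,k!}\right)^{2/k},
\]
and let $q$ be so large that $\tau\ge1$. Define a linear functional $\Lambda$ on polynomials in the variables $x_i$ as follows. If the variables occurring in a monomial are indexed by a stable set of size $s$, then $\Lambda$ maps this monomial to $\tau^s/|\Omega_s|$. All other monomials are mapped to $0$. Functionals that depend only on the size of a stable set are familiar from lower bounds for the planted clique problem, see e.g.~\cite{MPW}.

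\begin{lemma}\label{lem:pos}
If $B\subseteq V$ and $p$ is a polynomial of degree at most $d$, where $|B|+2d\le k$, then $\Lambda(x^Bp^2)\ge0$.
\end{lemma}

\begin{proof}
If $B$ is not stable, then $\Lambda(x^Bp^2)=0$. So let $B$ be stable and put $b=|B|$. The value $\Lambda(x^Bp^2)$ is unchanged by the following operations on $p$: setting $x_i=1$ for $i\in B$, replacing $x_i^2$ by $x_i$, and deleting a monomial $x^Y$ for which $B\cup Y$ is not stable. Thus we may assume that
\[
p=\sum_{m=0}^d\ \sum_{Y}p_m(Y)\,x^Y,
\]
where $Y$ runs over the $m$-sets disjoint from $B$ with $B\cup Y$ stable. We regard $p_m$ as a symmetric function on $\Omega_m(B)$.

In the expansion of $p^2$, a pair $(Y,Y')$ contributes to $\Lambda(x^Bp^2)$ only if $B\cup Y\cup Y'$ is stable. Group such pairs by the sizes $i$, $s$ and $t$ of $Y\cap Y'$, $Y\setminus Y'$ and $Y'\setminus Y$. These three sets can be ordered in $i!\,s!\,t!$ ways, so~\eqref{eq:omega} gives
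\begin{equation}\label{eq:moment}
\frac{|\Omega_b|}{\tau^b}\,\Lambda(x^Bp^2)=\sum_{i=0}^d\ \sum_{s,t=0}^{d-i}\frac{\tau^{i+s+t}}{i!\,s!\,t!}\;\E\bigl[p_{i+s}(U,S)\,p_{i+t}(U,T)\bigr].
\end{equation}
Here $(U,S,T)$ is uniform in $\Omega_{i+s+t}(B)$, and its three parts have lengths $i$, $s$ and $t$. Note that $b+i+s+t\le b+2d\le k$.

Let $\mathsf D$ be the operator that averages out the last coordinate. That is, for a function $g$ on $\Omega_{m+1}(B)$ and $Y\in\Omega_m(B)$, the value $(\mathsf Dg)(Y)$ is the mean of $g(Y,z)$ over $z\in\Omega_1(B\cup Y)$. Then $\|\mathsf Dg\|\le\|g\|$. For $0\le i\le d$ define
\[
g_i=\sum_{s=0}^{d-i}\frac{\tau^s}{s!}\,\mathsf D^sp_{i+s}.
\]
If each expectation in~\eqref{eq:moment} is replaced by $\E\bigl[(\mathsf D^sp_{i+s})(U)\,(\mathsf D^tp_{i+t})(U)\bigr]$, then the sum becomes $\sum_i\tau^i\|g_i\|^2/i!$. By Lemma~\ref{lem:mix} for the stable set $B\cup U$ and the Cauchy--Schwarz inequality, this replacement changes the expectation by at most $st\,\eps\|p_{i+s}\|\|p_{i+t}\|$. Hence
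\begin{equation}\label{eq:mainerr}
\frac{|\Omega_b|}{\tau^b}\,\Lambda(x^Bp^2)\ge\sum_{i=0}^d\frac{\tau^i}{i!}\|g_i\|^2-\eps\sum_{i=0}^d\ \sum_{s,t=0}^{d-i}\frac{st}{i!\,s!\,t!}\,\tau^{i+s+t}\|p_{i+s}\|\,\|p_{i+t}\| .
\end{equation}

Let $w=\max_i\tau^{i/2}\|g_i\|$. The first sum in~\eqref{eq:mainerr} is at least $w^2/d!$. To bound the second, note that the binomial theorem inverts the definition of the functions $g_i$:
\[
p_m=\sum_{s=0}^{d-m}\frac{(-\tau)^s}{s!}\,\mathsf D^sg_{m+s}.
\]
Since $\tau\ge1$, it follows that
\[
\|p_m\|\le w\sum_{s=0}^{d-m}\frac{\tau^{(s-m)/2}}{s!}\le \mathrm e\,w\,\tau^{d/2-m}.
\]
Therefore $\tau^{i+s+t}\|p_{i+s}\|\|p_{i+t}\|\le \mathrm e^2w^2\tau^{d-i}\le\mathrm e^2w^2\tau^{k/2}$. Also, the sum of $st/(i!\,s!\,t!)$ over all $i,s,t\ge0$ is $\mathrm e^3$. So the right-hand side of~\eqref{eq:mainerr} is at least
\[
w^2\left(\frac1{d!}-\mathrm e^5\eps\,\tau^{k/2}\right)=w^2\left(\frac1{d!}-\frac{3\mathrm e^5}{500\,k!}\right)\ge0,
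\]
as $3\mathrm e^5<500$ and $d\le k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Suppose that $\sigma^{k-2}f_\gamma$ becomes $\sum_jF_j(y)^2$ after substituting $x_i=y_i^2$. Each $F_j$ is a form of degree $k$. Grouping its monomials by the set of variables with odd exponent, we can write
\[
F_j=\sum_{B\subseteq V}y^B\,p_{j,B}(x),
\]
where $|B|+2\deg p_{j,B}=k$ whenever $p_{j,B}\ne0$. Averaging over all sign changes of the variables $y_i$ removes the cross terms and gives
\[
\sigma^{k-2}f_\gamma=\sum_j\sum_{B}x^Bp_{j,B}^2 .
\]
Thus $\Lambda(\sigma^{k-2}f_\gamma)\ge0$ by Lemma~\ref{lem:pos}.

Now $\Lambda$ vanishes on multiples of $x_ix_j$ with $ij\in E$, and it does not distinguish $x_i^2$ from $x_i$. So $\Lambda\bigl(\sigma^{k-2}x^T(I+A)x\bigr)=\Lambda(\sigma^{k-1})$, and we conclude that
\begin{equation}\label{eq:ratio}
\gamma\,\Lambda(\sigma^{k-1})\ge\Lambda(\sigma^k).
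\end{equation}
Let $S(j,s)$ be the number of partitions of a $j$-set into $s$ non-empty blocks. Expand $\sigma^j$ as a sum over sequences of $j$ vertices, and group the sequences by their pattern of equal entries. This gives $\Lambda(\sigma^j)=\sum_sS(j,s)\tau^s$ for $1\le j\le k$. Since $S(k,s+1)\ge S(k-1,s)$, we have $\Lambda(\sigma^k)\ge\tau\Lambda(\sigma^{k-1})>0$. Hence~\eqref{eq:ratio} implies $\gamma\ge\tau$, and so
\[
\vartheta^{(k-2)}(G)\ge\tau=c_k\,q^{1/k}\ge c_k\,n^{1/k^2},\qquad\text{where }c_k=(500\,k!)^{-2/k}.
\]
Finally, $n\to\infty$ as $q\to\infty$ by~\eqref{eq:nm}.
\end{proof}

\section{Remarks on the Lasserre hierarchy}\label{sec:las}

The certificate~\eqref{eq:main} has degree $k+1$, the smallest degree in which one can express that $G$ has no stable set of size $k+1$. The same threshold governs Lasserre's hierarchy~\cite{Las}. Let $\mathcal I$ be the ideal generated by $x_i^2-x_i$ for $i\in V$ and by $x_ix_j$ for $ij\in E$. Then $\las^{(t)}(G)$ is the infimum of those $\gamma$ for which $\gamma-\sigma$ is congruent modulo $\mathcal I$ to a sum of squares of polynomials of degree at most $t$. This is an upper bound on $\alpha(G)$, and it is known to be exact for $t\ge\alpha(G)$, see Laurent~\cite{Lau}. The first part of the next statement is elementary and may well be folklore. The second part shows that it is best possible.

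\begin{proposition}\label{prop:las}
Let $k\ge2$. Every graph $G$ with $\alpha(G)=k$ satisfies $\las^{(\lfloor k/2\rfloor+1)}(G)=k$. On the other hand, the graphs constructed in Section~\ref{sec:sharp} satisfy $\las^{(\lfloor k/2\rfloor)}(G)\ge c_k\,n^{1/k^2}$.
\end{proposition}

\begin{proof}
Let $h(z)=\binom zk$ if $k$ is odd, and $h(z)=\frac zk\binom zk$ if $k$ is even. Then $h\le0$ on $(-\infty,0]$ and $h\ge1$ on $[k,\infty)$. For $z\in[j,j+1]$, where $0\le j\le k-1$ is an integer, we have $|h(z)|\le(j+1)!\,(k-1-j)!/k!\le1$. So the univariate polynomial $(k-z)(1-h(z))$ is non-negative on the real line. Its degree is $2\lfloor k/2\rfloor+2$, and hence it is a sum of squares of polynomials of degree at most $\lfloor k/2\rfloor+1$. Moreover, modulo $\mathcal I$,
\[
(k-\sigma)\binom\sigma k=-(k+1)\binom\sigma{k+1}\equiv-(k+1)P_{k+1}=0 .
\]
Thus $k-\sigma\equiv(k-\sigma)(1-h(\sigma))$, which proves the first part.

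For the second part, note that $\Lambda$ vanishes on $\mathcal I$, that $\Lambda(1)=1$ and that $\Lambda(\sigma)=\tau$. By Lemma~\ref{lem:pos} with $B=\emptyset$, the functional $\Lambda$ is non-negative on squares of polynomials of degree at most $\lfloor k/2\rfloor$. So every admissible $\gamma$ is at least $\tau$.
\end{proof}

Two questions remain. We have not tried to optimize the exponent $1/k^2$ in Theorem~\ref{thm:sharp}, and we do not know its best value for $k\ge3$. Also, the telescoping in~\eqref{eq:main} uses that the coefficient $k-s$ is the same for all stable sets of size $s$. This fails when the vertices carry weights, and it would be interesting to decide whether level $\alpha(G)-1$ also suffices for the weighted stability number.

\end{document}
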